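\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quot}{Theorem}
\newcommand{\expo}{\operatorname{exp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}

\begin{document}
\title{Power maps and the exponent of the Schur multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the exponent of a finite $p$-group $G$ with that of
$H^3(G;\Z)$, or equivalently of its Schur multiplier $M(G)$. For every
prime $p$ and every $k \geq 1$ we construct a group of exponent $p^k$ whose
multiplier has an element of order $p^{\lfloor (3k-1)/2 \rfloor}$. So
Schur's exponent conjecture fails at every prime, and by an unbounded
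factor. In particular the conjecture that $\expo M(G)$ divides
$p \cdot \expo G$ is false.

A variant of the construction disproves Moravec's conjecture on the exponent
of the Bogomolov multiplier. Both results rest on a realization theorem:
every homogeneous function on an elementary abelian $p$-group is the
$p^2$-power map of some finite $p$-group.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

The letter $p$ denotes a prime, and $p=2$ is allowed. Three definitions are
needed to state the results.

\begin{defn}
The Schur multiplier of a finite group $G$ is $M(G)=H_2(G;\Z)$. Its dual is
$H^2(G;\QZ) \cong H^3(G;\Z)$, so these three groups have the same exponent.
\end{defn}

\begin{defn}
The Bogomolov multiplier $B_0(G)$ consists of the classes in $H^2(G;\QZ)$
which restrict to zero on every abelian subgroup of $G$ (see \cite{Bo}).
\end{defn}

\begin{defn}
Let $U$ be a finite dimensional $\F$-vector space. A function
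$\psi : U \rightarrow \F$ is homogeneous if $\psi(tu)=t\psi(u)$ for all
$t \in \F$ and $u \in U$.
\end{defn}

A basic question about the integral cohomology of a $p$-group is how far its
torsion can exceed the exponent of the group. Browder and Pakianathan
\cite{BP} took this up for uniformly powerful groups. They found that the
group of exponent $p^2$ attached to $\mathfrak{sl}_2$ has a class of order
$p^3$, which lies in degree $4$. No such excess is possible in degrees $1$
and $2$. The assertion that there is none in degree $3$,
\begin{equation}
\label{eq: schur}
\expo M(G) \text{ divides } \expo G,
\end{equation}
is known as Schur's exponent conjecture. It holds for powerful groups
\cite{LM}, and for $p$ odd it holds for groups of class at most $2p-2$
\cite{XZ}. Using the solution of the restricted Burnside problem, Moravec
\cite{M1} showed that $\expo M(G)$ is bounded by some function of $\expo G$.
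(See \cite{M3} for higher degrees.)

Counterexamples to \eqref{eq: schur} have been found by computer for three
primes. Bayes, Kautsky and Wamsley \cite{BKW} gave one of exponent $4$, and
Vaughan-Lee \cite{VL} gave ones of exponents $9$ and $5$. In each of them
$\expo M(G) = p \cdot \expo G$. To our knowledge no example was known with
$p \geq 7$, or with a larger ratio. Two replacements for \eqref{eq: schur}
have been proposed for $p$-groups (see \cite{T}). Thomas conjectured that
$\expo M(G)$ divides $p \cdot \expo G$, and Moravec that it divides
$(\expo G)^2$. Our main result is:

\begin{quot}[\ref{thm: main}]
For every prime $p$ and every $k \geq 1$ there is a finite $p$-group $G$ of
exponent $p^k$ such that $M(G)$ has an element of order
$p^{\lfloor (3k-1)/2 \rfloor}$.
\end{quot}

The case $k=3$ contradicts \eqref{eq: schur} at every prime, and the case
$k=5$ contradicts the conjecture of Thomas. Letting $k$ grow, one sees that
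there is no bound of the form $\expo M(G) \leq C_p (\expo G)^{s}$ with
$s<3/2$. (Moravec's quadratic bound is not decided here.)

The groups are built in a tower, and the step from one level to the next can
be applied to any $p$-group:

\begin{quot}[\ref{thm: step}]
Every nontrivial finite $p$-group $G$ is a quotient of a finite $p$-group
$G^*$ with
$$
\expo G^* \leq p^2 \expo G \quad \text{and} \quad
\expo M(G^*) \geq p^3 \expo M(G).
$$
\end{quot}

Moravec also conjectured that $\expo B_0(G)$ divides $\expo G$. He proved
this for metabelian groups and for groups of exponent $4$, among others
\cite{M2}, and it is known for $p$-groups of class at most $2p-1$ \cite{XZ}.
One more level in the tower shows that it is false at every prime:

\begin{quot}[\ref{thm: B0}]
For every prime $p$ and every $k \geq 2$ there is a finite $p$-group $G$ of
exponent $p^k$ such that $B_0(G)$ has an element of order
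$p^{\lfloor 3k/2 \rfloor -2}$. For $k \geq 6$ this exceeds $\expo G$.
\end{quot}

The starting point of \cite{BP} is that, for $p$ odd, a central extension of
one elementary abelian $p$-group by another has a linear $p$-power map. The
source of our extra torsion is that $p^2$-power maps can be as far from
linear as one likes:

\begin{quot}[\ref{thm: power}]
Let $\psi : U \rightarrow \F$ be homogeneous. Then there are a finite
$p$-group $P$, a surjection $P \rightarrow U$, written $g \mapsto \bar{g}$,
and a central element $z \in P$ of order $p$, such that
$$
g^{p^2}=z^{\psi(\bar{g})} \quad \text{for all } g \in P.
$$
\end{quot}

This is proved in section~\ref{sec: power}. In section~\ref{sec: schur} we
describe a class in $H^2(G;\QZ)$ by a conjugation invariant character, and
take a $p^3$-th root of that character. On $p^2$-th powers the root fails to
be invariant only by terms of order $p$, and a suitable power map cancels
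these terms. We work with surface groups rather than free groups, because
the fundamental class then certifies the order of the new cohomology class.
No machine calculation is used.

\section{Power maps}
\label{sec: power}

\subsection{Some preliminaries}

For any group $K$, we write $K^n$ for the subgroup generated by the $n$-th
powers, and we put $\Phi(K)=K^p[K,K]$. The core of a subgroup is the
intersection of its conjugates. The next two lemmas are standard.

\begin{lem}
\label{lem: core}
Suppose $A$ is normal in $B$, $B$ is normal in $C$, and both indices are
powers of $p$. Then the core of $A$ in $C$ has $p$-power index.
\end{lem}
\begin{proof}
There are finitely many conjugates $A_i$ of $A$, and each is normal of
$p$-power index in $B$. The group $B/\bigcap A_i$ embeds in the $p$-group
$\prod B/A_i$.
\end{proof}

Let $T$ be the group of upper unitriangular $(p+1) \times (p+1)$ matrices
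over $\F$, and let $E_{i,j}$ denote the matrix units. The center of $T$ is
$\{1+aE_{1,p+1} : a \in \F\}$.

\begin{lem}
\label{lem: product}
Let $R$ be a free group and let $\ell_1,\dots,\ell_p : R \rightarrow \F$ be
homomorphisms. There is a homomorphism $\rho : R \rightarrow T$ with
$$
\rho(r)^p = 1 + \ell_1(r) \cdots \ell_p(r)E_{1,p+1}
\quad \text{for all } r \in R.
$$
\end{lem}
\begin{proof}
Send each free generator $r$ to $1+\sum_i \ell_i(r)E_{i,i+1}$. The $(i,i+1)$
entry is a homomorphism $T \rightarrow \F$, so this entry of $\rho(r)$ is
$\ell_i(r)$ for every $r \in R$. Write $\rho(r)=1+X$. Then
$\rho(r)^p=1+X^p$. As $X$ is strictly upper triangular of size $p+1$, the
matrix $X^p$ is $E_{1,p+1}$ times the product of the $(i,i+1)$ entries
of $X$.
\end{proof}

\subsection{A formula of degree $p$ for a homogeneous function}

Lemma~\ref{lem: product} produces polynomials of degree $p$, whereas a
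homogeneous function on $\F^n$ may have degree close to $n(p-1)$. We now
lower the degree to $p$ by passing to a subgroup.

Let $F$ be free on $x_1,\dots,x_n$. Let $w \mapsto \bar{w}$ be the
homomorphism onto $U=\F^n$ which takes the $x_i$ to the standard basis, and
let $R$ be its kernel. To each $w \in F$ and each $j$ one attaches a function
$d_j(w) : U \rightarrow \F$, namely the image in $\F[U]$ of the Fox
derivative $\partial w/\partial x_j$ (see \cite{F}). In the Cayley graph of
$U$, the number $d_j(w)(h)$ counts with signs how often the path $w$,
started at $0$, crosses the $x_j$-edge which leaves $h$. Thus
\begin{equation}
\label{eq: fox}
d_j(ww')(h)=d_j(w)(h)+d_j(w')(h-\bar{w}), \qquad
\sum_{h \in U} d_j(w)(h)=\bar{w}_j,
\end{equation}
where $\bar{w}_j$ is the $j$-th coordinate of $\bar{w}$. In particular
$r \mapsto d_j(r)(h)$ is a homomorphism $R \rightarrow \F$ for each $j$
and $h$.

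Fix a homogeneous function $\psi$ on $U$. For each one dimensional subspace
$L$ of $U$, choose a coordinate $j(L)$ which does not vanish on $L$. By
homogeneity there is $a_L \in \F$ with $\psi(u)=a_Lu_{j(L)}$ for all
$u \in L$. For $r \in R$ define
\begin{equation}
\label{eq: B}
B(r)=\sum_L a_L \sum_{C \in U/L} \ \prod_{h \in C} d_{j(L)}(r)(h).
\end{equation}
Each coset $C$ has $p$ elements, so $B$ is a linear combination of products
of $p$ homomorphisms. (The inner sum is a transfer of a norm. The
cancellation of free orbits in the next proof is the one familiar from Smith
theory and from the Brauer homomorphism.)

\begin{lem}
\label{lem: formula}
$B(w^p)=\psi(\bar{w})$ for all $w \in F$.
\end{lem}
\begin{proof}
Put $u=\bar{w}$. By \eqref{eq: fox},
\begin{equation}
\label{eq: periodic}
d_j(w^p)(h)=\sum_{i=0}^{p-1}d_j(w)(h-iu).
\end{equation}
If $u=0$ this is zero, and so $B(w^p)=0=\psi(0)$.

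Suppose $u \neq 0$. Then $d_j(w^p)$ is invariant under translation by $u$.
If $u \notin L$, this translation permutes the cosets of $L$ in orbits of
length $p$, and the product in \eqref{eq: B} is constant on each orbit. So
$L$ contributes nothing to $B(w^p)$.

There remains the line $L$ through $u$. Put $j=j(L)$. By
\eqref{eq: periodic}, the function $d_j(w^p)$ takes the constant value
$t_C=\sum_{h \in C}d_j(w)(h)$ on each coset $C$ of $L$. The product over $C$
is therefore $t_C^p=t_C$. Using \eqref{eq: fox} once more,
$$
B(w^p)=a_L\sum_{C \in U/L} t_C=a_Lu_j=\psi(u). \qedhere
$$
\end{proof}

\subsection{Homogeneous functions are $p^2$-power maps}

Lemmas~\ref{lem: product} and \ref{lem: formula} each use one $p$-th power.
Together they give:

\begin{thm}
\label{thm: power}
Let $\psi : U \rightarrow \F$ be homogeneous. Then there are a finite
$p$-group $P$, a surjection $P \rightarrow U$, written $g \mapsto \bar{g}$,
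and a central element $z \in P$ of order $p$, such that
$$
g^{p^2}=z^{\psi(\bar{g})} \quad \text{for all } g \in P.
$$
\end{thm}
\begin{proof}
If $\psi=0$ take $P=U \times \Z/p$. So assume $\psi \neq 0$, and keep the
notation above. The group $R$ is free, so lemma~\ref{lem: product} gives a
homomorphism $\rho_{L,C} : R \rightarrow T$ for each product in
\eqref{eq: B}. Let $R_1$ be the subgroup of those $r \in R$ which every
$\rho_{L,C}$ maps into the center of $T$. Define a homomorphism
$$
\Psi : R_1 \rightarrow \F, \qquad
\Psi(r)=\sum_{L,C}a_L \cdot \big(\text{the $(1,p+1)$ entry of }
\rho_{L,C}(r)\big).
$$
For $r \in R$ we have $r^p \in R_1$ and $\Psi(r^p)=B(r)$. Taking $r=w^p$ and
using lemma~\ref{lem: formula}, we get $F^{p^2} \subseteq R_1$ and
\begin{equation}
\label{eq: Psi}
\Psi(w^{p^2})=\psi(\bar{w}) \quad \text{for all } w \in F.
\end{equation}

Let $N$ be the core of $\ker \Psi$ in $F$ and put $P=F/N$. Since $\ker \Psi$
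contains $\bigcap \ker \rho_{L,C}$, lemma~\ref{lem: core} shows that $P$ is
a finite $p$-group. It maps onto $U$ because $N \subseteq R$.

By \eqref{eq: Psi}, $\Psi$ is invariant under conjugation by $F$ on the
generators of $F^{p^2}$, and hence on all of $F^{p^2}$. It follows that
$F^{p^2} \cap N=F^{p^2} \cap \ker \Psi$. So $\Psi$ identifies the image of
$F^{p^2}$ in $P$ with $\F$, and this image is central. Let $z$ be the element
which corresponds to $1$. Then \eqref{eq: Psi} is the desired formula.
\end{proof}

\noindent
\textbf{Example:}

Let $\psi$ be nonzero on exactly one line of $\F^n$. Then $P$ has exponent
$p^3$, but all of its elements of order $p^3$ lie in a subgroup of index
$p^{n-1}$. For $p=n=2$ the dihedral group of order $16$ has a power map of
this kind.

\section{The Schur Multiplier}
\label{sec: schur}

\subsection{Surface groups}

For $g \geq 1$ put
$$
\Pi_g=\Big\langle a_1,b_1,\dots,a_g,b_g,c \ : \
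c \text{ is central}, \ \prod_{i=1}^g[a_i,b_i]=c \Big\rangle, \qquad
\pi_g=\Pi_g/\langle c \rangle.
$$
The genus will usually be dropped from the notation. Thus $\pi$ is the
fundamental group of a closed orientable surface, which we call a surface
group, and $\Pi$ is its central extension by $\Z$ corresponding to a
generator of $H^2(\pi;\Z)$. For a subgroup $K$ of $\pi$, we write
$\tilde{K}$ for its preimage in $\Pi$.

A subgroup $K$ of finite index $n$ is again a surface group, and the
restriction $H^2(\pi;\Z) \rightarrow H^2(K;\Z)$ takes a generator to $n$
times a generator. We need two consequences of this.

\begin{lem}
\label{lem: root}
Let $d,m \geq 1$ and let $K \subseteq \pi$ have finite index divisible by
$dm$. Let $\phi : \tilde{K} \rightarrow \QZ$ be a homomorphism with
$\phi(c)=1/m$. Then there is a homomorphism
$\theta : \tilde{K} \rightarrow \QZ$ with $d\theta=\phi$ and
$\theta(c)=1/(dm)$.
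\end{lem}
\begin{proof}
Let $n$ be the index and $h$ the genus of $K$. Then $\tilde{K}$ has a
presentation like that of $\Pi_h$, with the product of commutators equal to
$c^n$. So its abelianization is $\Z^{2h} \oplus \Z/n$, where $c$ generates
the second summand. Define $\theta$ on the first summand using the
divisibility of $\QZ$, and on the second by $\theta(c)=1/(dm)$.
\end{proof}

\begin{lem}
\label{lem: lift}
Let $S$ have index $p$ in a surface group $S'$, and let $\varepsilon$ be a
homomorphism from $S'$ to a finite elementary abelian $p$-group $U$. Then
$\varepsilon|_S$ lifts through every surjection of groups $P \rightarrow U$.
\end{lem}
\begin{proof}
The cup product is a nondegenerate alternating form on $H^1(S;\F)$. The
restriction $H^2(S';\F) \rightarrow H^2(S;\F)$ is zero. Hence the image of
$\Hom(U,\F)$ in $H^1(S;\F)$ is isotropic, and so it lies in a Lagrangian
subspace.

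Let $h$ be the genus of $S$. Every element of $Sp_{2h}(\Z)$ is induced by an
automorphism of $S$ (see chapter 6 of \cite{FM}). This group maps onto
$Sp_{2h}(\F)$, which is transitive on Lagrangian subspaces. So we may choose
standard generators $a_i,b_i$ of $S$ with $\varepsilon(b_i)=0$ for all $i$.
Then $\varepsilon|_S$ factors through the quotient of $S$ by the normal
closure of the $b_i$. This quotient is free on the $a_i$, so the lift exists.
\end{proof}

\subsection{Marked quotients}

\begin{defn}
Let $q \geq p$ and $m \geq 1$ be powers of $p$. A marked quotient of type
$(q,m)$ is a triple $(\pi,K,\phi)$ where:
\begin{enumerate}
\item $K$ is a normal subgroup of $\pi=\pi_g$, and $G=\pi/K$ is a finite
$p$-group of exponent dividing $q$;
\item $\phi : \tilde{K} \rightarrow \QZ$ is a homomorphism which is invariant
under conjugation by $\Pi$, and $\phi(c)=1/m$.
\end{enumerate}
We call $G$ the group of the marked quotient.
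\end{defn}

Since $\phi$ is invariant, the pairs $(k,-\phi(k))$ with $k \in \tilde{K}$
form a normal subgroup of $\Pi \times \QZ$. The quotient $\hat{G}$ is a
central extension
$$
0 \rightarrow \QZ \rightarrow \hat{G} \rightarrow G \rightarrow 1.
$$
Let $[\phi] \in H^2(G;\QZ)$ be its class.

\begin{pro}
\label{pro: marked}
(a) For a marked quotient of type $(q,m)$, the order of $[\phi]$ is divisible
by $m$. In particular $M(G)$ has an element of order $m$.

(b) Every nontrivial finite $p$-group $G$ is the group of a marked quotient
of type $(\expo G,\expo M(G))$.
\end{pro}
\begin{proof}
(a) If $n[\phi]=0$, then multiplication by $n$ on $\QZ$ extends to a
homomorphism $\hat{G} \rightarrow \QZ$. Composing with
$\Pi \rightarrow \hat{G}$, we get an extension of $n\phi$ to $\Pi$. As $c$ is
a product of commutators in $\Pi$, this forces $n\phi(c)=0$.

(b) Let $H \rightarrow G$ be a Schur cover. Its kernel $Z$ is central, lies
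in $[H,H]$, and is isomorphic to $M(G)$. Choose $t \in Z$ of order
$m=\expo M(G)$ and write $t=\prod_{i=1}^g[x_i,y_i]$ in $H$. By appending
pairs $(x,1)$ we may assume that the $x_i$ generate $H$. We get a surjection
$\Pi_g \rightarrow H$ with $c \mapsto t$, which induces a surjection
$\pi_g \rightarrow G$. Let $K$ be the kernel of the latter. For $\phi$, take
the composite of $\tilde{K} \rightarrow Z$ with a character of $Z$ which
sends $t$ to $1/m$.
\end{proof}

The following operation, which we call \emph{adding a handle}, enlarges the
group without changing the type. Let $\pi^+=\pi_{g+1}$ and $\Pi^+=\Pi_{g+1}$.
Let $\nu : \Pi^+ \rightarrow \Pi$ kill $a_{g+1}$ and $b_{g+1}$ and fix the
other generators, and write $\nu$ also for the induced map
$\pi^+ \rightarrow \pi$. Let $\chi : \pi^+ \rightarrow \F$ send $a_{g+1}$ to
$1$ and the other generators to $0$. Put
$$
K^+=\nu^{-1}(K) \cap \ker \chi.
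$$
Then $(\pi^+,K^+,\phi \circ \nu)$ is a marked quotient with group
$G \times \Z/p$. It still has type $(q,m)$ because $q \geq p$. Note that
$K^+$ has index $p$ in the surface group $\nu^{-1}(K)$, which is the
situation of lemma~\ref{lem: lift}.

\subsection{Correcting a root to a class function}

Let $(\pi,K,\phi)$ have type $(q,m)$ and group $G$. Put $U=K/\Phi(K)$, and
write $\bar{k} \in U$ for the image of $k \in \tilde{K}$. The group $\Pi$
acts on $U$ by conjugation, and it does so through the $p$-group $G$. For
$a \in \F$ we regard $a/p$ as an element of $\QZ$.

Suppose that $\eta : \tilde{K} \rightarrow \QZ$ is a homomorphism with
$p\eta=\phi$ and $\eta(c)=1/(pm)$. For $x \in \Pi$, the homomorphism
$k \mapsto \eta(xkx^{-1})-\eta(k)$ is killed by $p$ and vanishes on $c$. So
there is a linear map $\lambda_x : U \rightarrow \F$ with
\begin{equation}
\label{eq: lambda}
\eta(xkx^{-1})-\eta(k)=\lambda_x(\bar{k})/p.
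\end{equation}
From the definition,
\begin{equation}
\label{eq: cocycle}
\lambda_{xy}(u)=\lambda_x(yu)+\lambda_y(u).
\end{equation}

By \eqref{eq: lambda}, $\eta$ is invariant on the preimage of $\Phi(K)$. This
gives a way to multiply $q$ and $m$ by the same factor:

\begin{lem}
\label{lem: linear}
If there is a marked quotient of type $(q,m)$, there is one of type
$(pq,pm)$.
\end{lem}
\begin{proof}
Add handles until $|G| \geq pm$, so that $\eta$ exists by
lemma~\ref{lem: root}. Then take $(\pi,\Phi(K),\eta)$.
\end{proof}

On the whole of $\tilde{K}$ one cannot expect to make $\eta$ invariant by
adding a linear function of $\bar{k}$. We will see that a homogeneous
function is enough.

\begin{lem}
\label{lem: fixed}
Assume $|G| \geq pqm$. If $x \in \Pi$ fixes $u \in U$, then $\lambda_x(u)=0$.
\end{lem}
\begin{proof}
Let $L \subseteq \pi$ be generated by $K$ and the image of $x$. In
$\tilde{L}/\ker \phi$ the subgroup $\tilde{K}/\ker \phi$ is central, with
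cyclic quotient. So $\tilde{L}/\ker \phi$ is abelian, and $\phi$ extends to a
homomorphism $\phi' : \tilde{L} \rightarrow \QZ$.

The index of $L$ is a power of $p$, and it is at least $|G|/q \geq pm$. By
lemma~\ref{lem: root} there is a homomorphism
$\eta' : \tilde{L} \rightarrow \QZ$ with $p\eta'=\phi'$ and
$\eta'(c)=1/(pm)$. On $\tilde{K}$, the difference $\eta-\eta'$ is killed by
$p$ and vanishes on $c$. Hence $\eta(k)-\eta'(k)=\mu(\bar{k})/p$ for a linear
map $\mu : U \rightarrow \F$. Since $x \in \tilde{L}$, conjugation by $x$
preserves $\eta'$. Therefore $\lambda_x(u)=\mu(xu)-\mu(u)=0$.
\end{proof}

\begin{pro}
\label{pro: class}
Assume $|G| \geq pqm$. There is a homogeneous function
$\psi : U \rightarrow \F$ such that
$$
\tau(k)=\eta(k)+\psi(\bar{k})/p
$$
is invariant under conjugation by $\Pi$, for $k \in \tilde{K}$.
\end{pro}
\begin{proof}
Choose a representative $u$ of each orbit of $\F^{\times} \times \Pi$ on
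$U-\{0\}$. Put $\psi(0)=0$ and
$$
\psi(t \cdot xu)=-t\lambda_x(u) \qquad (t \in \F^{\times}, \ x \in \Pi).
$$
To see that this is well defined, suppose $t \cdot xu=t' \cdot x'u$. Then $u$
is an eigenvector of $y=x^{-1}x'$ with eigenvalue $t/t'$. As $y$ acts with
$p$-power order, we must have $t=t'$ and $yu=u$. Now \eqref{eq: cocycle} and
lemma~\ref{lem: fixed} give
$\lambda_{x'}(u)=\lambda_x(yu)+\lambda_y(u)=\lambda_x(u)$.

The function $\psi$ is homogeneous by construction. For $w=t \cdot xu$ and
any $y \in \Pi$, equation \eqref{eq: cocycle} gives
$$
\psi(yw)=-t\lambda_{yx}(u)=-t\lambda_y(xu)-t\lambda_x(u)
=\psi(w)-\lambda_y(w).
$$
The identity $\psi(yw)=\psi(w)-\lambda_y(w)$ also holds for $w=0$. Together
with \eqref{eq: lambda} it shows that $\tau$ is invariant.
\end{proof}

\subsection{Extending the tower}

The function $\tau$ is invariant but need not be a homomorphism.
Theorem~\ref{thm: power} lets us write it as a homomorphism evaluated on
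$p^2$-th powers.

\begin{pro}
\label{pro: step}
Let $G$ be the group of a marked quotient of type $(q,m)$. Then there is a
marked quotient of type $(p^2q,p^3m)$ whose group maps onto $G$.
\end{pro}
\begin{proof}
Call the given marked quotient $(\pi,K,\phi)$. After adding handles we may
assume $|G| \geq p^3qm$. By lemma~\ref{lem: root} there is a homomorphism
$\theta : \tilde{K} \rightarrow \QZ$ with
$$
p^3\theta=\phi, \qquad \theta(c)=1/(p^3m).
$$
Apply proposition~\ref{pro: class} to $\eta=p^2\theta$. This gives a
homogeneous function $\psi$ on $U=K/\Phi(K)$ and an invariant function $\tau$
on $\tilde{K}$. Let $P \rightarrow U$ and $z \in P$ be given by
theorem~\ref{thm: power} for this $\psi$.

Now add one more handle, and write $S=K^+$. Let $\varepsilon$ be the
composite $\nu^{-1}(K) \rightarrow K \rightarrow U$. By lemma~\ref{lem: lift},
$\varepsilon|_S$ lifts to a homomorphism $f : S \rightarrow P$. We regard
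$\varepsilon$ and $f$ as defined on $\tilde{S}$ as well, where they kill $c$.
We also pull $\theta$ and $\tau$ back to $\tilde{S}$ along $\nu$, without
changing their names. Then $p^3\theta$ and $\tau$ are invariant under
$\Pi^+$.

Put $S_1=f^{-1}\langle z \rangle$ and define a homomorphism
$\phi^* : \tilde{S}_1 \rightarrow \QZ$ by
$$
\phi^*(s)=\theta(s)+a/p \quad \text{when } f(s)=z^a.
$$
Then $\phi^*(c)=1/(p^3m)$. For every $s \in \tilde{S}$ we have
$f(s^{p^2})=z^{\psi(\varepsilon(s))}$. So $s^{p^2} \in \tilde{S}_1$ and
\begin{equation}
\label{eq: key}
\phi^*(s^{p^2})=p^2\theta(s)+\psi(\varepsilon(s))/p=\tau(s).
\end{equation}

Let $D$ be the core in $\pi^+$ of $\ker f \cap S^{p^3}[S,S]$. It has
$p$-power index by lemma~\ref{lem: core}. For $x \in \Pi^+$, the homomorphism
$s \mapsto \theta(xsx^{-1})-\theta(s)$ on $\tilde{S}$ is killed by $p^3$ and
vanishes on $c$. It therefore vanishes on $\tilde{D}$. Since $\phi^*=\theta$
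on $\tilde{D}$, we conclude that $\phi^*$ is invariant on $\tilde{D}$.

Finally put $K^*=D \cdot S^{p^2}$. This is a normal subgroup of $\pi^+$ of
$p$-power index, and it is contained in $S_1$. Its preimage $\tilde{K}^*$ is
generated by $\tilde{D}$ and the elements $s^{p^2}$ with $s \in \tilde{S}$.
This generating set is closed under conjugation by $\Pi^+$, and $\phi^*$ is
invariant on it by the last paragraph and \eqref{eq: key}. So $\phi^*$ is
invariant on $\tilde{K}^*$.

For $x \in \pi^+$ we have $x^q \in S$, and hence $x^{p^2q} \in K^*$. Thus
$(\pi^+,K^*,\phi^*)$ is a marked quotient of type $(p^2q,p^3m)$. Its group
maps onto $\pi^+/S \cong G \times \Z/p$.
\end{proof}

Combining this with the two parts of proposition~\ref{pro: marked}, we have
proved:

\begin{thm}
\label{thm: step}
Every nontrivial finite $p$-group $G$ is a quotient of a finite $p$-group
$G^*$ with
$$
\expo G^* \leq p^2 \expo G \quad \text{and} \quad
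\expo M(G^*) \geq p^3 \expo M(G).
$$
\end{thm}

It remains to choose the bottom of the tower. The group $\Z/p \times \Z/p$
has multiplier $\Z/p$, so there is a marked quotient of type $(p,p)$.
Applying proposition~\ref{pro: step} $j$ times gives type
$(p^{2j+1},p^{3j+1})$, and lemma~\ref{lem: linear} then gives type
$(p^{2j+2},p^{3j+2})$. So for every $k \geq 1$ there is a marked quotient of
type
\begin{equation}
\label{eq: types}
\big(p^k, \ p^{\lfloor (3k-1)/2 \rfloor}\big).
\end{equation}
Its group has exponent dividing $p^k$. Taking the product with $\Z/p^k$ makes
the exponent exactly $p^k$, and keeps the original multiplier as a direct
summand. By proposition~\ref{pro: marked}(a) we obtain:

\begin{thm}
\label{thm: main}
For every prime $p$ and every $k \geq 1$ there is a finite $p$-group $G$ of
exponent $p^k$ such that $M(G)$ has an element of order
$p^{\lfloor (3k-1)/2 \rfloor}$.
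\end{thm}

Passing to a Schur cover gives a statement which does not mention cohomology.

\begin{cor}
For every prime $p$ and every $k \geq 1$ there is a finite $p$-group $H$ in
which all $p^k$-th powers are central, while $[H,H]$ contains a central
element of order $p^{\lfloor (3k-1)/2 \rfloor}$.
\end{cor}

\subsection{The Bogomolov multiplier}

To get classes which vanish on abelian subgroups, we inflate to a group in
which few pairs of elements commute. (The next lemma is a version for surface
groups of a familiar property of the quotients $F/\Phi(R)$ of a free group.)

\begin{lem}
\label{lem: commute}
Let $(\pi,K,\phi)$ be a marked quotient whose group $G$ has a central
subgroup $E \cong (\Z/p)^3$. If $x,y \in \pi$ commute modulo $\Phi(K)$, then
their images generate a cyclic subgroup of $G$.
\end{lem}
\begin{proof}
The images generate an abelian subgroup $A$. Suppose it is not cyclic. Then
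$U=A/A^p$ has rank $2$, and $E$ has a subgroup $C$ of order $p$ with
$A \cap C=1$. Let $S \subset S'$ be the preimages in $\pi$ of $A$ and
$A \times C$. Then $S$ has index $p$ in $S'$, and the natural map
$S \rightarrow U$ extends to $S'$.

Let $P=\Z/p \wr \Z/p$. This group is nonabelian, $\Phi(P)$ is elementary
abelian, and $P/\Phi(P) \cong U$. By lemma~\ref{lem: lift} the map
$S \rightarrow U$ lifts to $f : S \rightarrow P$. We have
$f(K) \subseteq \Phi(P)$, so $f$ kills $\Phi(K)$. Hence $f(x)$ and $f(y)$
commute. But they generate $P$ modulo $\Phi(P)$, so they generate $P$. This
is a contradiction.
\end{proof}

\begin{thm}
\label{thm: B0}
For every prime $p$ and every $k \geq 2$ there is a finite $p$-group $G$ of
exponent $p^k$ such that $B_0(G)$ has an element of order
$p^{\lfloor 3k/2 \rfloor -2}$. For $k \geq 6$ this exceeds $\expo G$.
\end{thm}
\begin{proof}
By \eqref{eq: types} there is a marked quotient $(\pi,K,\phi)$ of type
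$(p^{k-1},m)$ with $m=p^{\lfloor 3k/2 \rfloor -2}$. After adding three
handles, we may assume that lemma~\ref{lem: commute} applies to it. Let
$\phi_1$ be the restriction of $\phi$ to the preimage of $\Phi(K)$. Then
$(\pi,\Phi(K),\phi_1)$ is a marked quotient of type $(p^k,m)$. Let $G_1$ be
its group. By proposition~\ref{pro: marked}(a), the order of $[\phi_1]$ is
divisible by $m$.

Suppose $x,y \in \Pi$ have commuting images in $G_1$. By
lemma~\ref{lem: commute}, the group $\langle \tilde{K},x,y \rangle/\ker \phi$
is cyclic modulo its central subgroup $\tilde{K}/\ker \phi$. It is therefore
abelian, and $\phi_1([x,y])=0$. So in the extension $\hat{G}_1$ defined by
$\phi_1$, the preimage of every abelian subgroup of $G_1$ is abelian. An
abelian extension by the divisible group $\QZ$ splits. Hence
$[\phi_1] \in B_0(G_1)$.

Take $G=G_1 \times \Z/p^k$. Inflation from $G_1$ to $G$ is injective and
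carries $B_0(G_1)$ into $B_0(G)$, which finishes the proof.
\end{proof}

\subsection{The exponents in various cases}

Let $p^{\mu_p(k)}$ be the largest exponent of $M(G)$, as $G$ runs over the
finite $p$-groups of exponent dividing $p^k$. It is finite by \cite{M1}.
Theorem~\ref{thm: step} and lemma~\ref{lem: linear} say that for $k \geq 1$,
$$
\mu_p(k+2) \geq \mu_p(k)+3 \quad \text{and} \quad
\mu_p(k+1) \geq \mu_p(k)+1.
$$
For a general prime we began with $\mu_p(1) \geq 1$. This gives, for
instance, a group of exponent $p^3$ with an element of order $p^4$ in its
multiplier, and a group of exponent $p^5$ with an element of order $p^7$.

For small primes one can begin instead with the groups of \cite{BKW} and
\cite{VL}. These show that $\mu_2(2) \geq 3$, $\mu_3(2) \geq 3$ and
$\mu_5(1) \geq 2$. Hence for all $k \geq 1$,
$$
\mu_2(k) \geq \lfloor 3k/2 \rfloor, \qquad
\mu_3(k) \geq \lfloor 3k/2 \rfloor, \qquad
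\mu_5(k) \geq \lfloor (3k+1)/2 \rfloor.
$$
So there is a group of exponent $16$ whose multiplier has an element of order
$64$, and a group of exponent $125$ whose multiplier has an element of order
$3125$. In this notation Moravec's quadratic conjecture reads
$\mu_p(k) \leq 2k$. The results above show that its coefficient $2$ cannot be
lowered below $3/2$ at any prime.

\end{document}
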